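# Contention Resolution at Capacity without Collision Detection

Claude

*Autonomous unpublished manuscript*

## Abstract

Packets that arrive as a Poisson process and share a clock can use a collision channel at rate $0.487$. When an adversary chooses the arrivals and there is no clock, the best known rate is $1/e$, and that rate requires collision detection. Without collision detection, only a small unspecified constant is known.

We show that adversarial arrivals cost no throughput. For every feedback model in which successes are recognizable, our clockless algorithm sustains every rate below the Poisson capacity of that model against an adaptive adversary. No higher rate is possible. In particular, rate $0.378>1/e$ is achievable without collision detection, and every rate below $0.487$ is achievable with it. The algorithm adapts to the ordinary channel the design with which Bender et al. [1] reach throughput $1-o(1)$ on coded radio networks.

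## 1 Introduction

In the ***contention-resolution*** problem, packets arrive over time at a shared channel. Time is slotted, and a packet is delivered when it is the only one to transmit in a slot. With ***collision detection***, packets can tell silence, success and collision apart. Without it, they learn only whether a slot was a success. The ***throughput*** of an algorithm is the largest arrival rate that it can absorb without building up a large backlog.

The classical theory assumes Poisson arrivals. With collision detection, the splitting algorithm of Gallager [11] and Tsybakov and Mikhailov [19] is stable at every rate below $0.487$, and no algorithm is stable above $0.5683$ [18]. Without collision detection, Foss, Hajek and Turlikov [10] achieve every rate below $1/e$.

**Adversarial arrivals have seemed to cost throughput.** Splitting algorithms rely on a common clock and on known arrival statistics. Recent work gives up both. Bender, Fineman, Gilbert and Young [3] obtain constant throughput under adversarial arrivals, and Chang, Jin and Pettie [6] raise the constant to $1/e-\varepsilon$. Both results use collision detection. Without it, even constant throughput was open until the work of Bender, Kopelowitz, Kuszmaul and Pettie [2], whose constant is small and unspecified.

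To our knowledge, no published algorithm for this setting exceeds $1/e$ with collision detection, or approaches $1/e$ without it. *How much throughput must be given up when arrivals are adversarial and there is no clock?*

**Making control a lower-order cost.** Our approach comes from the Decodable Backoff Algorithm of Bender, Gilbert, Kuhn, Kuszmaul and Médard [1], which runs on a channel that can decode simultaneous transmissions. It serves packets in groups that act together for an epoch, and admission control keeps new arrivals away from the group. The groups are large enough that all coordination costs only $o(1)$ slots per packet. Its throughput is therefore that of the decoder.

We use the same design on the ordinary channel, with a near-optimal Poisson algorithm in place of the decoder. The coded channel offers two conveniences that we must replace. It tolerates a wide range of group sizes, whereas a Poisson algorithm needs an accurate load. It also has audible silent slots, which tell newcomers when to enter. Without collision detection, a newcomer cannot tell an empty channel from a congested one. It must eventually transmit, and it may then disrupt the group.

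**Results.** Let $C$ be the Poisson capacity of the feedback model (Definition 2). Call an adversary ***$(\lambda,w)$-bounded*** if it injects at most $\lambda u+w$ packets in any $u$ consecutive slots, where $w\ge1$.

**Theorem 1.** *Fix any feedback model in which successes are recognizable. For every $\lambda<C$ there is a constant $K$ such that the Gated Backoff Algorithm guarantees the following against every adaptive $(\lambda,w)$-bounded adversary.*

*(i) With probability at least $1-\exp(-w^{1/11})$, at all times $t$ the backlog is at most $K(w+\ln^{11}t)$.*

*(ii) For every $Y\ge K(w+\ln^{11}t)$, a given packet injected in slot $t$ is delivered within $Y^K$ slots with probability at least $1-1/Y$.*

*For $\lambda>C$, no algorithm satisfies (i), even with a global clock.*

**Corollary 2.** *Guarantees (i) and (ii) are achievable for every $\lambda\le0.378$ without collision detection, for every $\lambda<0.487$ with collision detection, and for every $\lambda<1$ when the channel reports the number of transmitters.*

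Theorems 12, 14 and 16 give the three parts of Theorem 1, and Section 7.2 gives the corollary. The algorithm does not know $w$.

Theorem 1 reduces the adversarial question to the classical one of computing $C$, which remains open for both kinds of feedback with finitely many symbols above. As in [1], we measure throughput by backlog. We do not bound the "implicit throughput" of [2], which also charges for slots in which only a few packets are present. Unlike [3, 6], we do not consider jamming, which rules out constant throughput in the absence of collision detection [2, 7].

**Other related work.** The closest work is [2], and we borrow three of its ideas. Successes serve as synchronization signals. A running batch jams a control subchannel to keep others out. Finally, a counting argument shows that $m$ packets running backoff cannot keep the contention logarithmic for more than $O(m)$ slots. In [2], each of these costs a constant factor, and the control subchannel alone takes half the slots. Here their total cost is arbitrarily small.

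Estimating the size of a batch before resolving it is due to Greenberg, Flajolet and Ladner [13] and to Cidon and Sidi [8], who assume collision detection and a common start. Humblet [14] showed, for Poisson arrivals with collision detection, that packets need not hear the channel before they arrive. Poisson algorithms for success/failure feedback go back to [15, 17]. We do not claim that $0.378$ is the best Poisson rate for this feedback, and any better rate transfers through Theorem 1.

Other work studies energy [4], delivered packets that remain as coordinators [9], and packets that hear only their own acknowledgments [5, 12].

## 2 Collision Channel Model

### Our model

At the start of each slot, the adversary injects packets. It knows everything that happened in earlier slots, including all coin tosses. Each packet present then decides whether to transmit. If exactly one transmits, the slot is a ***success*** and that packet leaves. The ***backlog*** is the number of packets present.

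If $j$ packets transmit, every packet present hears $F(j)$. We assume only that $F(j)\ne F(1)$ for $j\ne1$. Without collision detection, $F$ takes two values. With it, $F(j)=\min\{j,2\}$.

All packets run the same code with private randomness. They have no identifiers and no global clock, and they know nothing about slots before their arrival. A transmission conveys nothing beyond the feedback.

### Poisson capacity

We view a Poisson algorithm as a search for random points, as in [16].

**Definition 1.** A ***plan*** of length $n$ and width $h$ chooses, for each step $i\le n$, a Borel subset of $[0,h)$ as a function of the feedback from earlier steps. It is played on a Poisson process of intensity $1$. If the chosen set contains $j$ remaining points, the feedback is $F(j)$, and if $j=1$ that point is removed. The ***yield*** of the plan is the expected number of points removed.

**Definition 2.** The ***Poisson capacity*** $C$ is the supremum, over all plans, of yield divided by length.

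**Examples.** The one-step plan that chooses $[0,1)$ shows that $C\ge1/e$. Running copies of a plan one after another on disjoint intervals gives a longer plan with the same yield per step. Section 7 shows that $C$ is the threshold rate for Poisson arrivals.

## 3 Gated Backoff Algorithm

**Parameters.** Fix $\lambda<C$ and let $\varepsilon=(C-\lambda)/7$. By repeating a near-optimal plan, we obtain a plan $\mathcal P$ of some length $T-1$ and width $h\ge1$ whose yield is at least $(\lambda+5\varepsilon)T$. Set
$$\delta=\min\Big\{\frac{\varepsilon}{5h},\frac1{500}\Big\},\qquad \alpha=\frac{\varepsilon\delta}{20}.$$
Choose an integer $L\ge4T$ so large that
$$\sum_{g\ge L}g\,e^{-\sqrt g/(32T)}\le\frac{\varepsilon}{12},\tag{1}$$
and set
$$\beta=\min\Big\{\frac{\varepsilon}{384T},\frac{\alpha\delta^2}{3200L}\Big\}.$$

**Types of slots.** The ***offset*** of a slot is its distance from the latest earlier success. A slot is a ***gate slot*** if its offset is a multiple of $L$, and a ***data slot*** otherwise. A packet that has heard one success can classify all later slots.

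A success in a gate slot is a ***gate success***. It ends the current ***epoch***, and the next epoch begins in the following slot. For the analysis, we regard time $0$ as a gate success.

**Admission control.** A packet is in one of three states.

1. It is ***new*** until it first hears a success, and then it starts waiting. In its $r$-th slot, a new packet is silent if $r\le L$, and otherwise transmits with probability $\beta/r$.
2. A ***waiting*** packet is silent in data slots. If its $r$-th slot since it last started waiting is a gate slot, it transmits with probability $\beta/r$.
3. At a gate success, every packet that was already waiting or active becomes ***active*** for the next epoch.

New and waiting packets are called ***inactive***.

**Phases of an epoch.** The active packets all know the index $\tau=1,2,\dots$ of the current slot within the epoch. In a gate slot, each transmits with probability $1/(2\sqrt\tau)$. This rule overrides the ones below, which govern data slots.

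1. **Sizing.** Each active packet transmits with probability
$$q(\tau)=\alpha\ln(e\tau)/\tau .$$
The phase ends with the first slot $\sigma$ by which the epoch has had at least $\sigma^{1/4}$ successes. The packets then estimate their number as $\hat N=3\sigma/(4\alpha)$. Note that $\hat N\ge\max\{h,2\}$.

2. **Service.** This phase consists of $\lceil\delta\hat N/T\rceil$ ***blocks*** of $T$ consecutive slots. The first slot of a block is a ***probe***, in which each active packet transmits with probability $1/\hat N$. Each active packet then draws a fresh uniform ***mark*** in $[0,\hat N)$. For the rest of the block the packets follow $\mathcal P$, and a packet transmits when its mark lies in the chosen set.

3. **Closing.** All remaining active packets start waiting. The epoch continues until a gate success.

**Algorithm highlights.** At most about a $1/L$ fraction of the slots are gate slots, so the control subchannel is nearly free. While many packets are active, they collide in every gate slot and keep the epoch open.

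Inactive packets can affect service only after $L-1$ consecutive failures. Probes make such runs rare, and since $\beta$ is tiny, sustaining a run takes many arrivals per slot.

Sizing is accurate because, with $N$ active packets, the success probability in slot $\tau$ is roughly $\tau^{-\alpha N/\tau}$. The number of successes therefore crosses $\tau^{1/4}$ sharply, near $\tau=4\alpha N/3$. Service is longer than sizing by a factor of about $\delta/\alpha=20/\varepsilon$.

## 4 Potential Function

We evaluate the potential at the start of each epoch, before the arrivals of its first slot. Suppose that there are then $N$ active packets and $P$ waiting packets, and let $Q=N+P$. Define
$$\Phi=\max\{Q,\,4P\}.$$
The two components play different roles.

1. The term $Q$ is the backlog.
2. The term $4P$ is a surcharge on packets that were still new at the gate success and so missed admission. It ensures that when the backlog is close to the potential, most packets are active.

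The potential in [1] also has a surcharge for inactive packets. Its terms for contention and for the smallest probability are not needed here, because each epoch computes its own estimate.

## 5 Throughput Analysis

We show that an epoch with large potential reduces it by a constant factor. Fix an epoch, condition on its past, and fix any
$$Y\ge\max\{\Phi,K_0w\},$$
where $K_0$ is a sufficiently large constant. Constants may depend on the parameters of Section 3. We ignore the rounding of quantities of order $Y$. An event holds ***with overwhelming probability*** (w.o.p.) if it fails with probability $\exp(-\Omega(Y^{1/10}))$.

### 5.1 Bounding interference

The ***contention*** of a set of packets in a slot is the sum of their transmission probabilities. If they transmit independently, with probabilities at most $1/2$ and contention $x$, then
$$\Pr[\text{none}]\ge4^{-x},\qquad \Pr[\text{exactly one}]\ge x4^{-x},\qquad \Pr[\text{at most one}]\le(1+2x)e^{-x}.\tag{2}$$

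Suppose that slots are selected online, each before its coins are tossed. The ***hazard*** $H$ of the selected slots is the sum of their conditional success probabilities. Let $S$ count their successes.

**Lemma 3.** *For every $z>0$, the probability that $S\ge2H+z$ ever holds is at most $e^{-z/2}$. The same bound applies to $H\ge2S+z$. Both bounds remain true if only the successes of one given packet are counted in $S$ and $H$.*

*Proof.* An indicator $X$ with conditional mean $p$ satisfies $\mathbb E[2^X]\le e^p$ and $\mathbb E[2^{-X}]\le e^{-p/2}$. Thus $2^Se^{-H}$ and $2^{-S}e^{H/2}$ are nonnegative supermartingales starting at $1$. Each event forces one of them to reach $e^{z/2}$, so the maximal inequality applies. ∎

**Lemma 4.** *Any two gate slots are at least $L$ apart. Any $2L$ consecutive slots in which no active packet is delivered contain a gate slot.*

*Proof.* The first claim follows from the definition of offsets. For the second, suppose that the first $L-1$ slots contain no success. Then the first $L$ slots have consecutive offsets, and one of them is a gate slot.

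Otherwise, let $s$ be a success among the first $L-1$ slots. A next success before slot $s+L$ would be in a data slot, so its sender would have to be new. But every new packet arrived after $s$ and is still silent. Hence $s+L$ is a gate slot. ∎

Let $\nu$ denote the contention of the inactive packets in a slot. Call the slot ***quiet*** if $\nu\le(\delta/20)\ln Y$, and ***loud*** otherwise. By (2), in a quiet slot all inactive packets are silent with probability at least $Y^{-\delta/12}$. If no packet is active, a quiet slot is a success with probability at least
$$\min\{\nu/4,\;Y^{-\delta/12}\}.\tag{3}$$

**Lemma 5.** *Consider at most $Y$ consecutive slots of the epoch, during which at most $4Y$ distinct packets are present. At most $\alpha\delta Y/(10L)$ of these slots are loud. In particular, this holds for the first $Y$ slots of the epoch.*

*Proof.* Within an epoch, a packet has at most one stretch as a new packet and one as a waiting packet. Each stretch contributes at most $\beta\ln(eY)$ to the sum of $\nu$ over these slots. That sum is therefore at most $16\beta Y\ln Y$, and at most $320\beta Y/\delta\le\alpha\delta Y/(10L)$ slots are loud. The first $Y$ slots see at most $Q+Y+w\le4Y$ packets. ∎

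### 5.2 Evolution of the potential function

We first show that no epoch adds much to the backlog, however few packets are active.

**Lemma 6.** *W.o.p., the epoch has no active packets after its first $Y/100$ slots.*

*Proof.* If $\sigma\le4\alpha Y$, then $\hat N\le3Y$, and service ends by slot $4\alpha Y+3\delta Y+T\le Y/100$. So suppose that after slot $4\alpha Y$ the epoch is still sizing and still has an active packet. There have then been fewer than $Y^{1/4}$ successes. Let $M$ be the number of active packets after slot $3\alpha Y$.

**Case 1: $M\ge\sqrt Y$.** In each data slot of $(2\alpha Y,3\alpha Y]$, the active contention lies between $Y^{-1/2}/3$ and $(\ln Y)/2$. By (2), exactly one active packet transmits with probability at least $Y^{-0.7}$. By Lemmas 4 and 5, the interval has at least $\alpha Y/2$ quiet data slots. The hazard of its slots is therefore $\Omega(Y^{0.3-\delta/12})$, which is far more than $Y^{1/4}$.

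**Case 2: $M<\sqrt Y$.** Split $(3\alpha Y,4\alpha Y]$ into pieces of $2L$ slots. All but $Y^{1/4}$ pieces contain no success, and so contain a gate slot. By Lemma 5, there are at least $\alpha Y/(4L)$ quiet gate slots. In each, the active contention lies between $1/(2\sqrt Y)$ and $1/\sqrt\alpha$. The gate slots thus have hazard $\Omega(Y^{1/2-\delta/12})$, yet none is a success.

By Lemma 3, w.o.p. neither case occurs. ∎

**Lemma 7.** *W.o.p., at every time in the epoch, at most $Y/5$ of the packets present arrived during the epoch.*

*Proof.* Assume the conclusion of Lemma 6, and suppose that the bound first fails in slot $t^*$. Divide the epoch into segments of $u=Y/100$ slots, and let segment $J$ contain $t^*$. Each earlier segment sees at most $4Y$ packets. By Lemmas 4 and 5, each of the segments $2,\dots,J-1$ has at least $u/(4L)$ quiet gate slots.

Let $m_j$ count the packets that arrived in segment $j$ and are present at $t^*$. At most $3u+w\le Y/10$ packets arrive in three segments, so $\sum_{j\le J-3}m_j\ge Y/10$.

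Fix $j\le J-3$. Throughout segment $j+2$, the $m_j$ packets have age between $u$ and $3u$. Whether new or waiting, each transmits in gate slots with probability at least $\beta/(3u)$. By (3), the gate slots of segment $j+2$ have hazard at least
$$\frac{u}{4L}\min\Big\{\frac{\beta m_j}{12u},\,Y^{-\delta/12}\Big\}\ \ge\ \min\Big\{\frac{\beta m_j}{48L},\,\sqrt Y\Big\}.$$
Summing over $j$, the gate slots before $t^*$ have hazard at least $\sqrt Y$, and none is a success. By Lemma 3, w.o.p. this does not happen. ∎

The next three lemmas show that an epoch with many active packets runs at nearly the rate of the plan.

**Lemma 8.** *If $N\ge Y/2$, then w.o.p. no gate success occurs before the closing phase, and $(1-\delta)N\le\hat N\le(1+\delta)N$.*

*Proof.* By Lemma 6, we need only consider the first $Y/100$ slots. Until closing, at least $Y/4$ packets are active in these slots. Their contention in a gate slot is at least $\sqrt Y/8$, so (2) and a union bound give the first claim.

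Let $\sigma^*=4\alpha N/3$, so that $\hat N/N=\sigma/\sigma^*$. While sizing lasts, at least $N-Y^{1/4}\ge(1-\delta/2)N$ packets are active.

**Sizing does not end early.** A success requires that at most one active packet transmit. In the first $\sqrt Y$ slots the active contention is $\Omega(\sqrt Y)$, so w.o.p. there is no success.

Now let $\sqrt Y\le\tau\le(1-\delta)\sigma^*$, and suppose that sizing reaches slot $\tau$. Since $q$ is decreasing, the active contention in every data slot up to $\tau$ is at least
$$(1-\delta/2)Nq(\tau)\ \ge\ \tfrac34(1+\delta/2)\ln\tau .$$
By (2), each such slot is a success with probability at most $\tau^{-3/4-\delta/4}$. Apply Lemma 3 with $z=Y^{1/10}$. W.o.p., for all such $\tau$, the number of successes is at most $2\tau^{1/4-\delta/4}+Y^{1/10}<\tau^{1/4}$.

**Sizing does not end late.** Suppose that sizing continues past $(1+\delta)\sigma^*$. By Lemmas 4 and 5, the interval $((1+\delta/2)\sigma^*,(1+\delta)\sigma^*]$ has at least $\alpha\delta Y/6$ quiet data slots. In each, the active contention $x$ satisfies
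$$1\le x\le\frac{3\ln Y}{4(1+\delta/2)}\le\Big(\frac34-\frac\delta3\Big)\ln Y .$$
Here $q(\tau)=O(\ln Y/Y)$, so exactly one active packet transmits with probability at least $xe^{-x}/2$. Each of these slots is therefore a success with probability at least $\frac12Y^{-3/4+\delta/4}$.

The hazard is $\Omega(Y^{1/4+\delta/4})$, but there are fewer than $Y^{1/4}$ successes. By Lemma 3, w.o.p. this does not happen. ∎

For the next two lemmas, assume that $N\ge Y/2$, and condition on a sizing phase with $\hat N$ in the range of Lemma 8. Let $\ell$ be the scheduled length of the service phase. Then
$$\sigma\le2\alpha N,\qquad \delta Y/3\le\ell\le2\delta N .$$
At most one packet leaves per slot. Hence the number $M$ of active packets satisfies, throughout service,
$$1-4\delta\le M/\hat N\le1+2\delta.\tag{4}$$
If a gate success interrupts service, we stop all sums there. By Lemma 8, w.o.p. there is no interruption.

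The service phase begins just after a success. Cut it after every success, and call the pieces ***gaps***. A gap is ***long*** if it has at least $L$ slots.

**Lemma 9.** *W.o.p., the long gaps have total length at most $\varepsilon\ell/3$.*

*Proof.* Call a long gap of length $g$ ***heavy*** if at least $12g/\varepsilon$ packets arrive in it, and ***light*** otherwise. At most $\ell+w\le2\ell$ packets arrive during service, so the heavy gaps have total length at most $\varepsilon\ell/6$.

Condition on the history before some gap, fix $g\ge L$, and suppose that the gap is light and has length $g$. Its first $g-1$ slots are failures. They include at least $g/T-1-g/L\ge g/(2T)$ probes that are data slots.

The only inactive packets that transmit in these probes are those that arrived during the gap. Their contention, summed over the gap, is at most
$$\frac{12g}{\varepsilon}\,\beta\ln(eg)\le\frac{g}{16T}\log_2g .$$
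So at least $g/(4T)$ of these probes have $\nu\le\frac14\log_2g$. In each, all inactive packets are silent with probability at least $g^{-1/2}$. By (4), exactly one active packet transmits with probability at least $1/4$. The hazard is thus at least $\sqrt g/(16T)$. By Lemma 3, the gap is light and of length $g$ with probability at most $e^{-\sqrt g/(32T)}$.

Let $V_j$ be the length of the $j$-th gap if it is light, and $0$ otherwise. By (1), $V_j$ has conditional mean at most $\varepsilon/12$. There are at most $\ell$ gaps, and w.o.p. every $V_j$ is at most $Y^{1/4}$. Azuma's inequality, applied to $\min\{V_j,Y^{1/4}\}$, gives $\sum_jV_j\le\varepsilon\ell/6$ w.o.p. ∎

**Lemma 10.** *W.o.p., the service phase delivers at least $(\lambda+2\varepsilon)\ell$ packets.*

*Proof.* Let $W_i$ be the number of points that $\mathcal P$ would remove if played undisturbed on the marks of block $i$. The number of marks in $[0,h)$ is binomial with parameters $M$ and $h/\hat N$. Given their number, these marks are independent and uniform. By the standard Poisson approximation and (4), their total variation distance from a Poisson process of intensity $1$ is at most
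$$M(h/\hat N)^2+h\,|M/\hat N-1|\le5\delta h\le\varepsilon .$$
Thus $W_i\in[0,T]$ has conditional mean at least $(\lambda+4\varepsilon)T$. By Azuma's inequality, w.o.p. $\sum_iW_i\ge(\lambda+3\varepsilon)\ell$.

A gap that is not long contains no gate slot, and no inactive packet transmits in it. So a block that meets no long gap delivers at least $W_i$ packets. A long gap of length $g$ meets at most $g/T+2\le3g/T$ blocks, and so costs at most $3g$ deliveries. By Lemma 9, the total loss is at most $\varepsilon\ell$. ∎

**Lemma 11.** *With probability at least $1-\exp(-Y^{1/11})$, all of the following hold.*

- *The backlog is at most $2Y$ throughout the epoch.*
- *The conclusion of Lemma 6 holds.*
- *If the epoch ends, the next one has potential at most $(1-\varepsilon\delta/3)Y$.*

*Proof.* Assume the conclusions of Lemmas 6 and 7. The backlog is then always at most $Q+Y/5\le2Y$.

Let $Q'$ and $P'$ refer to the next epoch. The packets counted by $P'$ were new at the final gate success, so they arrived during this epoch. Hence $4P'\le4Y/5$. It remains to bound $Q'$.

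**Case 1: $Q\le3Y/4$.** Then $Q'\le19Y/20$.

**Case 2: $Q>3Y/4$.** Since $P\le Y/4$, we have $N\ge Y/2$, so Lemmas 8–10 apply.

At least $Y/4$ packets start waiting when service ends, and none of them can leave before a gate success. In every gate slot among the next $\alpha Y$ slots, their contention is at least $\beta/(4\alpha)$. If the epoch lasts that long, Lemmas 4 and 5 give $\Omega(Y)$ quiet gate slots, whose hazard is $\Omega(Y^{1-\delta/12})$ by (3). By Lemma 3, w.o.p. the closing phase takes at most $\alpha Y$ slots.

The epoch therefore has length at most $\ell+3\alpha Y$. The number of arrivals in it is at most
$$\lambda\ell+3\alpha Y+w\ \le\ \lambda\ell+\varepsilon\delta Y/4\ \le\ (\lambda+\varepsilon)\ell .$$
By Lemma 10, $Q'\le Q-\varepsilon\ell\le(1-\varepsilon\delta/3)Y$.

The failure probabilities sum to at most $\exp(-Y^{1/11})$ when $K_0$ is large. ∎

### 5.3 Bounding the potential

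**Theorem 12.** *With probability at least $1-\exp(-w^{1/11})$, the backlog at every time $t$ is $O(w+\ln^{11}t)$.*

*Proof.* Let $Y_t=K_1(w+\ln^{11}t)$, where $K_1=\max\{K_0,8^{11}\}$. Fix $t$. The first epoch has potential $0$, and slot $t$ lies in one of the first $t$ epochs. Apply Lemma 11 to these epochs in turn, with $Y=Y_t$. The backlog at time $t$ is at most $2Y_t$, except with probability
$$t\exp(-Y_t^{1/11})\le t^{-3}\exp(-4w^{1/11}).$$
Summing over $t$ completes the proof. ∎

## 6 Latency Analysis

Fix a packet $p$ injected in slot $t$, and let $Y\ge K(w+\ln^{11}t)$ for a large constant $K$. Apply Lemma 11 to the first $t+Y^3+1$ epochs. Except with probability $Y^{-2}$, its conclusions hold in all of them, and we work on this event. Let $b=16L/\beta$.

We first show that an epoch containing $p$ accumulates hazard steadily.

**Lemma 13.** *Consider one of these epochs. Let $s$ be the last slot before the epoch or the last slot before $p$ arrives, whichever is later. If the epoch continues and $p$ is present through slot $s+mY$, then the gate slots in $(s,s+mY]$ have hazard at least $(\ln m-1)/b$.*

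*Proof.* For $1\le k<m$, the interval $(s+kY,s+(k+1)Y]$ has no active packets and sees at most $4Y$ packets. By Lemmas 4 and 5, it has at least $Y/(4L)$ quiet gate slots. In each, $p$ transmits with probability at least $\beta/((k+1)Y)$. By (3), the interval contributes hazard at least $1/(b(k+1))$. Sum over $k$. ∎

**Theorem 14.** *With probability at least $1-1/Y$,packet $p$ is delivered within $Y^{O(1)}$ slots.*

*Proof.* Consider the epoch in which $p$ arrives and the next $Y^3$ epochs. Apply Lemma 13 with $m=\lceil eY^{10b}\rceil$, together with Lemma 3. In each of these epochs, $p$ spends more than $mY$ slots with probability at most $Y^{-5}$. By a union bound, we may assume that $p$ spends $Y^{O(1)}$ slots in all of them together.

Suppose that $p$ survives all these epochs. In the last $Y^3$ of them, $p$ is waiting or active. Let $m_0=\lceil e^{b+1}\rceil$, and select the gate slots among the first $m_0Y$ slots of each such epoch. By Lemma 13, each epoch contributes either a success or hazard at least $1$ to the selected slots. Thus $S+H\ge Y^3$. By Lemma 3, w.o.p. $S\le2H+Y$, and so $H\ge Y^3/4$.

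In a selected slot, the packets transmit independently with probabilities $r_j\le1/2$, and $r_p\ge\beta/(m_0Y)$. Given a success, the sender is $p$ with probability
$$\frac{r_p/(1-r_p)}{\sum_jr_j/(1-r_j)}\ \ge\ \frac{\beta}{2m_0Y^2}.$$
The hazard of $p$'s own success is therefore $\Omega(Y)$. By Lemma 3, $p$ survives with probability $e^{-\Omega(Y)}$. All the failure probabilities together are less than $1/Y$. ∎

## 7 Capacity Analysis

### 7.1 Optimality

**Lemma 15.** *Under Poisson arrivals of rate $\mu$, every algorithm delivers at most $Ct$ packets in expectation in the first $t$ slots. This holds even with a global clock, shared randomness, and access to all past feedback.*

*Proof.* Fix the shared randomness. Let a point $x\in[0,\mu t)$ represent a packet that arrives in slot $\lfloor x/\mu\rfloor+1$ and reads its private randomness from the fractional part of $x/\mu$. A Poisson process of intensity $1$ then generates the correct arrivals. Given the earlier feedback, whether an undelivered packet transmits is a function of $x$. So the algorithm is a plan of length $t$. ∎

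Conversely, let $\mu<\lambda$, and choose $\theta>0$ with $\mu(e^\theta-1)\le\theta\lambda$. By a Chernoff bound and a union bound over intervals, Poisson arrivals of rate $\mu$ are $(\lambda,w)$-bounded up to time $t$, except with probability $t^2e^{-\theta w}$. Taking $w=\ln^2t$ in Theorem 12 shows that every Poisson rate below $C$ can be served with polylogarithmic backlog. Thus $C$ is the threshold for Poisson arrivals.

**Theorem 16.** *Let $\lambda>C$, and let $w$ be large. For every algorithm, some $(\lambda,w)$-bounded adversary forces backlog $\Omega(w^2)$ at time $w^2$ with probability $\Omega(1)$.*

*Proof.* Let $\mu=(C+\lambda)/2$ and $t=\lceil w\rceil^2$. The adversary injects Poisson arrivals of rate $\mu$, and stops if it is about to violate its bound. As just shown, it stops before time $t$ with probability $o(1)$.

By Lemma 15 and Markov's inequality, with probability $\Omega(1)$ at most $(C+\mu)t/2$ packets are delivered by time $t$. With probability $1-o(1)$, the number of arrivals is $(\mu-o(1))t$. The backlog is then $\Omega(t)$. It was also $\Omega(w^2)$ at time $w^2$, since only $O(w)$ packets arrive in between. ∎

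### 7.2 Explicit rates

With collision detection, the splitting algorithm [11, 19] is stable at every Poisson rate below $0.487$. When the channel reports the number of transmitters, Pippenger [16] serves Poisson traffic at rates arbitrarily close to $1$. By Lemma 15, $C\ge0.487$ in the first model and $C=1$ in the second. The following theorem completes the proof of Corollary 2.

**Theorem 17.** *Without collision detection, $C>0.378$.*

*Proof.* The plan repeats the following cycle, each time on fresh disjoint intervals $A$ and $B$ of lengths $2/3$ and $1$.

1. Choose $A\cup B$. On success, end the cycle.
2. Choose $A$. On failure, end the cycle.
3. Choose $B$. On success, end the cycle. On failure, choose independent samples of $B$ of density $2/5$ until one succeeds, and then repeat this step.

The $i$-th sample consists of the points whose position in $B$ has $i$-th base-$5$ digit equal to $0$ or $1$.

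Let $J$ be the number of points in $B$, which is Poisson with mean $1$. Step 3 is reached exactly when $A$ has one point and $J\ge1$, and it then removes all $J$ points. With $i$ points remaining, it spends one step on $B$. If $i\ge2$, it also spends an expected $1/\big(i\cdot\frac25(\frac35)^{i-1}\big)$ steps on samples.

Write $\varphi(x)=xe^{-x}$. The expected number of successes in a cycle is
$$\varphi(5/3)+\varphi(2/3)\,(2-1/e)>0.8734 .$$
The expected length of a cycle is
$$2-\varphi(5/3)+\varphi(2/3)\,(1+R),\qquad R=\sum_{i\ge2}\frac{\Pr[J\ge i]}{i\cdot\frac25(\frac35)^{i-1}} .$$
The terms of $R$ for $i=2,\dots,7$ are at most $0.5506$, $0.1859$, $0.0550$, $0.0142$, $0.0032$ and $0.0007$. Since $\Pr[J\ge i+1]\le\Pr[J\ge i]/(i+1)$, each later term is at most $5/24$ of the one before. Hence $R<0.81$, and the expected length is less than $2.3048$.

Stopping after $n$ steps gives a plan of width $5n/3$. By the renewal-reward theorem, its yield per step converges to a limit greater than $0.8734/2.3048>0.378$. ∎
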